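\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{openq}[thm]{Open Question}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Prob}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\haus}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\sff}{\mathrm{II}}
\newcommand{\m}{\mathbf m}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\title[Quantitative isoperimetry on average]{The sharp quantitative isoperimetric inequality holds on average in closed manifolds of every dimension}
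\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M^n,g)$ be a closed Riemannian manifold of any dimension, and let $v\in(0,1)$. We prove that, for almost every metric conformal to $g$, the isoperimetric set enclosing the fraction $v$ of the volume is unique, up to complement if $v=1/2$, and satisfies the quantitative isoperimetric inequality with the sharp exponent $2$. The probability that the stability constant is less than $\eps$ is $O(\eps)$, and this rate is optimal. As a consequence, isoperimetric boundaries are nondegenerate for a Baire generic metric. Generic stability was known only for $n\le 8$, where it rests on the smoothness of the boundaries.

We also prove that every perimeter minimizer in a Euclidean ball, whatever its singularities, satisfies a sharp stability inequality with a dimensional constant.
\end{abstract}

\maketitle
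\tableofcontents

\section{Introduction}

This paper concerns the stability of isoperimetric sets in a smooth, closed, connected Riemannian manifold $(M^n,g)$, with no restriction on $n\ge2$. We write $|F|$ and $P(F)$ for the volume and the perimeter of a set $F$. For $v\in(0,1)$ we let $\A(g,v)$ be the class of sets of finite perimeter with $|F|=v|M|$, and we define the isoperimetric profile
\[
I(g,v):=\min\{P(F):F\in\A(g,v)\}.
\]
The minimizers are called isoperimetric sets. Their boundaries are smooth constant mean curvature hypersurfaces away from a closed set of dimension at most $n-8$, see \cite{Morgan}. Singularities do occur, see \cite{MSN}.

An isoperimetric set $E\in\A(g,v)$ satisfies the \emph{sharp quantitative isoperimetric inequality} with constant $\kappa$ if
\begin{equation}\label{eq:QII}
P(F)-P(E)\ge\kappa\,\alpha(E,F)^2\qquad\text{for all }F\in\A(g,v).
\end{equation}
Here $\alpha(E,F):=|F\Delta E|$ if $v\ne1/2$, and $\alpha(E,F):=\min\{|F\Delta E|,|F\Delta(M\setminus E)|\}$ if $v=1/2$. Smooth deformations of $E$ show that the exponent $2$ cannot be lowered. We let $\kappa(g,v)$ be the supremum of the numbers $\kappa\in[0,1]$ such that \eqref{eq:QII} holds for some isoperimetric set $E$. If $\kappa(g,v)>0$, then the isoperimetric set is unique, up to complement when $v=1/2$.

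Chodosh, Engelstein and Spolaor \cite{CES} showed that \eqref{eq:QII} can fail, with any exponent, even if $E$ is unique. They also proved that the sharp exponent is valid for generic metrics and volumes when $n\le7$. Our main result removes the bound on the dimension, with genericity understood in the sense of measure. To state it, fix any sequence $(f_i)_{i\ge1}\subset C^\infty(M)$ such that
\begin{equation}\label{eq:basis}
\operatorname{span}\{f_i\}\text{ is dense in }C^1(M),\qquad \sum_i\|f_i\|_{C^k}<\infty\quad\text{for every }k.
\end{equation}
For instance, one can take small multiples of the eigenfunctions of the Laplacian. We endow $Q:=[-1,1]^{\N}$ with the product $\Prob$ of the uniform probability measures, and we set
\begin{equation}\label{eq:gt}
g_t:=\exp\Big(2\sum_it_if_i\Big)\,g .
\end{equation}

\begin{thm}\label{thm:main}
Let $(M^n,g)$ be a closed connected Riemannian manifold with $n\ge2$, let $(f_i)$ satisfy \eqref{eq:basis}, and let $v\in(0,1)$. Then there is a constant $C$ such that
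\begin{equation}\label{eq:main}
\Prob\big(\{t\in Q:\kappa(g_t,v)<\eps\}\big)\le C\eps\qquad\text{for every }\eps>0.
\end{equation}
In particular, the metrics $g'$ with $\kappa(g',v)>0$ are $C^\infty$-dense in every conformal class. Moreover, for almost every $t\in Q$ one has $\kappa(g_t,v')>0$ for almost every $v'\in(0,1)$.
\end{thm}

Let $L:=\Delta+|\sff|^2+\mathrm{Ric}(\nu,\nu)$ be the Jacobi operator on the regular part $\reg\partial E$ of an isoperimetric boundary. We say that $E$ is \emph{nondegenerate} if there is no nonzero $u\in W^{1,2}(\reg\partial E)$ such that $\int u=0$ and $Lu$ is constant. When $\partial E$ is smooth, this is the same as strict volume preserving stability.

\begin{cor}\label{cor:bumpy}
Let $M^n$ be a closed connected manifold with $n\ge2$, and let $v\in(0,1)$. For a residual set of smooth metrics $g$, every isoperimetric set in $\A(g,v)$ is nondegenerate. The same holds within each conformal class.
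\end{cor}

The estimate \eqref{eq:main} is optimal, already on surfaces.

\begin{thm}\label{thm:example}
On the flat torus $\R^2/\mathbb Z^2$ there are a sequence $(f_i)$ satisfying \eqref{eq:basis} and a constant $c>0$ such that $\Prob(\{t:\kappa(g_t,2/5)<\eps\})\ge c\eps$ for every $\eps\in(0,1)$.
\end{thm}

Our analysis near the singular set also gives an inequality that needs no perturbation.

\begin{thm}\label{thm:universal}
There is $c=c(n)>0$ with the following property. If $E$ minimizes the perimeter in $B_2\subset\R^n$ and $F\Delta E\subset B_1$, then
\[
P(F;B_{7/4})-P(E;B_{7/4})\ge c\,|F\Delta E|^2 .
\]
\end{thm}

Sharp quantitative isoperimetric inequalities go back to Fusco, Maggi and Pratelli \cite{FMP} in $\R^n$. For smooth minimizers their relation with strict stability is well understood, see \cite{White,MorganRos,CL,AFM,DPM,CES}. Beyond the smooth range, Marshall-Stevens, Niu and Parise \cite{MSNP} proved that isoperimetric boundaries are generically smooth and nondegenerate when $n=8$. Niu \cite{NiuUnique} then obtained generic uniqueness in every dimension, and pointed out that generic regularity and nondegeneracy remain open in higher dimensions. Theorem \ref{thm:main} and Corollary \ref{cor:bumpy} settle the second question. They say nothing about the first. Even for area minimizing hypersurfaces, generic regularity is known only for $n\le11$, see \cite{CMS,CMSW}.

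The inequality in Theorem \ref{thm:universal} was proved for the Lawson cones by De Philippis and Maggi \cite{DPM} and Liu \cite{Liu}. Niu \cite{NiuRegular,NiuCones} extended it to all minimizing cones, with a constant depending on the cone, by using the dilation invariant foliations on the two sides. Our argument does not need $E$ to be a cone.

We now describe the two parts of the proof of Theorem \ref{thm:main}.

\subsection*{Stability in finitely many directions for many metrics}
Our starting point is an idea of Antonelli, Pozzetta and Semola \cite{APS}. On manifolds with nonnegative Ricci curvature they face stability operators that do not pass to the limit. They get around this by reading the second variation off the isoperimetric profile. The profile is concave, so its second derivative is a measure, and the Hardy--Littlewood inequality controls this measure at all scales around most volumes. At such volumes, the comparison that proves concavity can be run backwards and gives information on the isoperimetric sets.

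We face a similar difficulty for a different reason. On a singular boundary, the Jacobi operator of the regular part does not account for competitors that modify the singularities. We therefore apply the idea of \cite{APS} to $I(g_t,v)$, seen as a semiconcave function of $t_1,\dots,t_N$. Wherever the maximal function of its Laplacian is at most $1/\delta$, the deficit of a competitor is at least a multiple of $\delta$ times the squared variation of $N$ moments, see Proposition \ref{prop:moments}. In qualitative form, the link between differentiability of a value function and uniqueness or quadratic growth of minimizers is classical, see for instance \cite{Mane,BDL}.

\subsection*{Stability in all directions}
It remains to show that finitely many moments control the volume $|F\Delta E|$. By the selection principle of Cicalese and Leonardi \cite{CL}, in the penalized form of \cite{AFM}, we may assume that $\partial F$ is a graph over compact parts of $\reg\partial E$, and there elliptic estimates suffice. The main point is that $F\Delta E$ cannot concentrate at the singular set, see Proposition \ref{prop:nonconc}. Submodularity of the perimeter reduces this to nested almost minimizers. For these we prove a nonlinear Harnack inequality, Lemma \ref{lem:harnack}, which bounds the volume between the two boundaries in a ball by their median distance. Its proof builds on Simon's use \cite{Simon} of the Bombieri--Giusti inequality \cite{BG} for the Jacobi field generated by two nested minimizers. No assumption on the tangent cones is needed.

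\subsection*{Open Questions}
For $n\le7$ the result of \cite{CES} holds on an open and dense set of metrics. We obtain \eqref{eq:QII} on a dense set of full measure, and only nondegeneracy on a residual set.

\begin{openq}
Decide whether $\{g:\kappa(g,v)>0\}$ is residual in every dimension.
\end{openq}

The next question has a positive answer for $n\le7$, by \cite{CES}.

\begin{openq}
Let $g$ be real analytic. Decide whether the isoperimetric deficit controls some power of the $L^1$ distance from the family of isoperimetric sets.
\end{openq}

The known facts on $\Lambda$-minimizers that we use are listed as \ref{A:reg}--\ref{A:BG} in Appendix \ref{app}. Constants denoted by $C$ may change from line to line, and we pass to subsequences without relabeling.

\section{The example: Proof of Theorem \ref{thm:example}}

We force the isoperimetric set to jump as $t_1$ varies. For areas in $(1/\pi,1-1/\pi)$, the isoperimetric sets of the flat torus are the horizontal and the vertical strips, and they have perimeter $2$, see \cite{HHM}. Fix a smooth $\frac15$-periodic function $\psi$ with mean zero, $\min\psi=-2$ and $\max\psi=1$. For small $a>0$ set
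\[
f_1(x,y):=a\,(\psi(x)-\psi(y)),
\]
and complete $f_1$ to a sequence satisfying \eqref{eq:basis} and $\sum_{i\ge2}\|f_i\|_\infty\le a^2$.

As $a\to0$, the isoperimetric sets in $\A(g_t,2/5)$ and their perimeter measures approach those of strips of width $2/5$, uniformly in $t$. Hence, for small $a$, each of them is either of horizontal or of vertical type, and two sets of different types have symmetric difference of volume at least $2/5$.

Let $t_1=1$. There is a vertical strip in $\A(g_t,2/5)$ whose sides are within $O(a)$ of minimum points of $\psi$, and its perimeter is $2-4a+O(a^2)$. An isoperimetric set of horizontal type would have flat perimeter at least $2$, hence $g_t$-perimeter at least $2-2a-o(a)$. So, for a fixed small $a$, all isoperimetric sets are of vertical type when $t_1=1$. In the same way they are all of horizontal type when $t_1=-1$.

Fix $(t_i)_{i\ge2}$. Each type occurs for a closed set of values of $t_1$, so both occur at some $t_1^*\in[-1,1]$. For $|t_1-t_1^*|\le\delta$, with $\delta$ small, transport two isoperimetric sets of different types by the diffeomorphisms introduced in Section \ref{sec:moments}. We get two sets in $\A(g_t,2/5)$ with deficit at most $C\delta$ and with symmetric difference of volume at least $1/3$. Any given set is at distance at least $1/6$ from one of them, so $\kappa(g_t,2/5)\le36C\delta$. The constant $C$ does not depend on $(t_i)_{i\ge2}$, and Fubini's theorem concludes the proof. \qed

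\section{Stability in finitely many directions for many metrics}\label{sec:moments}

Here we extract a weak form of \eqref{eq:QII} from the profile. We fix $g$, $(f_i)$ and $v$, we define $g_t$ by \eqref{eq:gt} for $t$ in the larger compact cube $\widehat Q:=[-3,3]^\N$, and we write $I(t):=I(g_t,v)$.

We first use Moser's construction \cite{Moser} to identify the classes of competitors. Let $\varrho_t$ be the density of the normalized volume measure of $g_t$ with respect to that of $g$. Solve $\Delta_g\psi_t=1-\varrho_t$, and let $\Psi_t$ be the time one map of the vector field $\nabla\psi_t/(1-a+a\varrho_t)$, where $a\in[0,1]$ is the time. Then $\Psi_t$ sends the normalized volume of $g$ to that of $g_t$, so it maps $\A(g,v)$ onto $\A(g_t,v)$. All derivatives of $\Psi_t$, with respect to the point and to the variables $t_i$, are continuous on $\widehat Q\times M$. Differentiating in $t_i$, we see that the vector field $Y_{t,i}:=(\partial_{t_i}\Psi_t)\circ\Psi_t^{-1}$ satisfies
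\begin{equation}\label{eq:divY}
\dv Y_{t,i}=-n(f_i-\bar f_i).
\end{equation}
Here $\bar f$ is the mean of $f$ on $M$, and all quantities refer to $g_t$. We define the \emph{moments} of a set of finite perimeter $F$ by
\begin{equation}\label{eq:defmu}
\mu_{t,i}(F):=\int_{\partial^*F}\big((n-1)f_i+\dv_{\partial F}Y_{t,i}\big)\,d\haus^{n-1}.
\end{equation}
If $F$ has bounded mean curvature $H_F$, as in \ref{A:first}, and $\lambda\in\R$, then \eqref{eq:divY} gives
\begin{equation}\label{eq:muCMC}
\Big|\mu_{t,i}(F)-(n-1)\int_{\partial F}f_i+n\lambda\int_F(f_i-\bar f_i)\Big|\le C_i\,P(F)\,\|H_F-\lambda\|_\infty .
\end{equation}

\begin{prop}\label{prop:moments}
For every $N\ge1$ there is $C_N$ with the following property. For every $\delta\in(0,1]$ there is a closed set $\mathcal G_\delta\subset Q$, with $\Prob(Q\setminus\mathcal G_\delta)\le C_N\delta$, such that for every $t\in\mathcal G_\delta$ and every isoperimetric set $E\in\A(g_t,v)$ one has
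\begin{equation}\label{eq:growth}
P(F)-P(E)\ge\delta\sum_{i=1}^N\big(\mu_{t,i}(F)-\mu_{t,i}(E)\big)^2
\end{equation}
for all $F\in\A(g_t,v)$ with $P(F)\le P(E)+1$.
\end{prop}

\begin{proof}
We may assume that $\delta$ is small. We view $\tau\in\R^N$ as a sequence that vanishes after the $N$-th term. Constants may depend on $N$, but not on $t$ or $\delta$.

\medskip
\textbf{Step 1.} We show that $I$ is semiconcave. For $F\in\A(g_t,v)$ set
\[
p_F(\tau):=P_{g_{t+\tau}}\big(\Psi_{t+\tau}\circ\Psi_t^{-1}(F)\big).
\]
By the area formula, as long as $t+\tau\in\widehat Q$ we have
\begin{equation}\label{eq:pF}
p_F(\tau)\ge I(t+\tau),\qquad \partial_ip_F(0)=\mu_{t,i}(F),\qquad |\nabla p_F|+|\nabla^2p_F|\le CP(F).
\end{equation}
The function $I$ is bounded and continuous on $\widehat Q$. If we freeze $(t_i)_{i>N}$, it is an infimum of functions that are uniformly bounded in $C^2([-3,3]^N)$. Hence $J:=C(t_1^2+\dots+t_N^2)-I$ is convex and uniformly Lipschitz, and $\Delta J$ is a nonnegative measure of mass at most $C$ on $[-2,2]^N$.

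\medskip
\textbf{Step 2.} We show that at most points $I$ is touched from below by a paraboloid. Let $A\ge1$. By the Hardy--Littlewood inequality, all $z\in[-1,1]^N$ outside a set of measure $C/A$ satisfy
\[
\Delta J(B_r(z))\le Ar^N\qquad\text{for every }r\le1.
\]
For such a point, let $\widetilde J\ge0$ be the difference between $J$ and a supporting affine function at $z$. Then
\[
\fint_{\partial B_r(z)}\widetilde J=c_N\int_0^r\rho^{1-N}\Delta J(B_\rho(z))\,d\rho\le CAr^2 .
\]
Since $\widetilde J$ is nonnegative and subharmonic, $\widetilde J\le CAr^2$ in $B_{r/2}(z)$. Thus there is $q\in\R^N$ such that
\begin{equation}\label{eq:below}
I(t+\tau)\ge I(t)+q\cdot\tau-C_0A|\tau|^2\qquad\text{for }|\tau|\le1/2,
\end{equation}
where $t=(z,(t_i)_{i>N})$. Any such $q$ is bounded by the Lipschitz constant of $I$. So the set of $t\in Q$ for which \eqref{eq:below} holds with some $q$ is closed. By Fubini's theorem, its complement has probability at most $C/A$.

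\medskip
\textbf{Step 3.} We run the comparison of Step 1 backwards. Assume \eqref{eq:below}, and let $F\in\A(g_t,v)$ satisfy $P(F)\le I(t)+1$. By \eqref{eq:pF},
\[
P(F)-I(t)\ge(q-\nabla p_F(0))\cdot\tau-C_1A|\tau|^2\qquad\text{for }|\tau|\le1/2 .
\]
We may assume $C_1\ge|q-\nabla p_F(0)|$, and then we can take $\tau=(q-\nabla p_F(0))/(2C_1A)$. This gives
\[
P(F)-I(t)\ge\frac{|q-\nabla p_F(0)|^2}{4C_1A}.
\]
The choice $F=E$ shows that $q=\nabla p_E(0)$. Hence \eqref{eq:growth} holds if $A:=1/(4C_1\delta)$.
\end{proof}

\section{Stability in all directions}

We now pass from the moments to the volume of the symmetric difference. It is important that $N$ below does not depend on $\delta$.

\begin{thm}\label{thm:upgrade}
There are $N\ge1$ and $c\in(0,1)$, depending only on $g$, $(f_i)$ and $v$, with the following property. Let $t\in Q$ and $\delta\in(0,1]$. Let $E\in\A(g_t,v)$ be an isoperimetric set satisfying \eqref{eq:growth} for all $F\in\A(g_t,v)$ with $P(F)\le P(E)+1$. Then \eqref{eq:QII} holds for $g_t$ with $\kappa=c\delta$.
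\end{thm}

The proof rests on two statements that are valid for arbitrary smooth metrics. Given an isoperimetric set $E$ with mean curvature $H$, we define for every set $F$
\[
\D(F):=P(F)-P(E)-H(|F|-|E|).
\]
Since the perimeter is submodular and $\D(E)=0$, we have
\begin{equation}\label{eq:submod}
\D(F\cup E)+\D(F\cap E)\le\D(F).
\end{equation}
The first statement says that the volume constraint can be dropped at a quadratic cost.

\begin{lemma}\label{lem:quadratic}
Let $v\in(0,1)$, and let $\mathcal K$ be a $C^\infty$-compact set of metrics on $M$. There is $K\ge1$ such that, for every $g\in\mathcal K$, every isoperimetric set $E\in\A(g,v)$, and every set $F\subset M$ of finite perimeter,
\begin{align}
P(F)&\ge P(E)-K\,\big||F|-|E|\big|,\label{eq:linear}\\
\D(F)&\ge-K|F\Delta E|^2.\label{eq:quadratic}
\end{align}
In particular $E$ is a $K$-minimizer and $|H|\le K$.
\end{lemma}

The second says that competitors with quadratically small deficit do not concentrate at the singular set. We write $B_\rho(Z)$ for the $\rho$-neighborhood of a set $Z$. Along a sequence of metrics $g_j$, objects with index $j$ are always measured with $g_j$.

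\begin{prop}\label{prop:nonconc}
Let $g_j\to g_\infty$ smoothly, and let $E_j\in\A(g_j,v)$ be isoperimetric sets converging to $E$. Let $0<s_j\to0$, and let $F_j$ satisfy
\[
|F_j\Delta E_j|\le s_j,\qquad \D_j(F_j)\le s_j^2 .
\]
Then $|(F_j\Delta E_j)\cap B_{\rho_j}(\sing\partial E)|=o(s_j)$ for every sequence $\rho_j\to0$.
\end{prop}

We first derive the main results from these statements, and we prove the statements afterwards.

\subsection{Proof of Theorem \ref{thm:upgrade} given Lemma \ref{lem:quadratic} and Proposition \ref{prop:nonconc}}

Suppose that the theorem fails with $N=j$ and $c=1/j$, for every $j\ge2$. We get $t^j\in Q$, numbers $\delta_j\in(0,1]$, isoperimetric sets $E_j$ for $g_j:=g_{t^j}$ that satisfy \eqref{eq:growth} with $N=j$ and $\delta=\delta_j$, and sets $F_j'\in\A(g_j,v)$ with
\begin{equation}\label{eq:contra}
P(F'_j)-P(E_j)<\frac{\delta_j}{j}\,\alpha(E_j,F_j')^2 .
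\end{equation}
We may assume that $t^j\to t$, so that $g_j\to g_t$ smoothly, and that $E_j\to E$ and $F_j'\to F'$ in $L^1$. Since $I$ is continuous, $E$ and $F'$ are isoperimetric and the perimeters converge. Let $H_j$, $H$, $H'$ be the mean curvatures of $E_j$, $E$, $F'$, and let $K$ be given by Lemma \ref{lem:quadratic} for the family of metrics \eqref{eq:gt}.

\medskip
\textbf{Step 1.} We reduce to the case $F'=E$. By \eqref{eq:growth}, \eqref{eq:contra} and Reshetnyak's continuity theorem, $\mu_{t,i}(F')=\mu_{t,i}(E)$ for every $i$. By \eqref{eq:muCMC} and \eqref{eq:basis}, this is an equality of measures:
\[
(n-1)\haus^{n-1}|_{\partial F'}-nH'(\chi_{F'}-v)\vol=(n-1)\haus^{n-1}|_{\partial E}-nH(\chi_E-v)\vol .
\]
Comparing singular parts, we get $\partial F'=\partial E$. Hence $F'\Delta E$ has zero perimeter. So either $F'=E$, or $F'=M\setminus E$ and $v=1/2$. In the second case we replace each $F_j'$ by its complement. Thus
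\[
0<s_j:=|F_j'\Delta E_j|\to0,\qquad P(F_j')-P(E_j)\le\delta_js_j^2/j .
\]

\medskip
\textbf{Step 2.} We select better competitors. Let $F_j$ minimize
\begin{equation}\label{eq:selection}
P(F)+2K\big||F|-|E_j|\big|+\big(|F\Delta E_j|-s_j\big)^2
\end{equation}
among all sets, and put $\eps_j:=\big||F_j\Delta E_j|-s_j\big|$. Comparing with $F_j'$ and using \eqref{eq:linear}, we find $\eps_j^2\le s_j^2/j$. Therefore
\begin{equation}\label{eq:size}
\eps_j=o(s_j),\qquad|F_j\Delta E_j|=(1+o(1))s_j .
\end{equation}
The sets $F_j$ are $\Lambda$-minimizers for a fixed $\Lambda$, and they converge to $E$.

If $|F_j|\ne|E_j|$ for infinitely many $j$, the first variation of \eqref{eq:selection} shows that $H_{F_j}$ is within $2\eps_j$ of one of the constants $\pm2K$, see \ref{A:first}. In the limit we get $|H|=2K$, which is false. So $F_j\in\A(g_j,v)$ for large $j$, and $P(F_j)-P(E_j)\le\delta_js_j^2/j$. Now \eqref{eq:growth} gives
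\begin{equation}\label{eq:smallmoments}
\mu_{t^j,i}(F_j)-\mu_{t^j,i}(E_j)=o(s_j)\qquad\text{for every }i.
\end{equation}
The first variation of \eqref{eq:selection} also gives
\[
\int_{\partial F_j}H_{F_j}\varphi+2K\Big|\int_{\partial F_j}\varphi\Big|+2\eps_j\int_{\partial F_j}|\varphi|\ge0
\]
whenever $\varphi$ is the normal component of a smooth vector field, and hence for every $\varphi\in L^1(\partial F_j)$. Taking $\varphi$ with mean zero, we find constants $\lambda_j$ such that
\begin{equation}\label{eq:lagrange}
\|H_{F_j}-\lambda_j\|_\infty\le2\eps_j .
\end{equation}

\medskip
\textbf{Step 3.} We linearize. Let $w_j$ be the function that describes $\partial F_j$ as a graph over $\partial E_j$, as in \ref{A:graph}. On compact subsets of $\reg\partial E$ we have $\|w_j\|_{L^1}\le Cs_j$ and $L_jw_j=H_j-\lambda_j+o(s_j)$. We claim that
\begin{equation}\label{eq:lambda}
|\lambda_j-H_j|\le Cs_j .
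\end{equation}
If not, along a subsequence the functions $w_j/(H_j-\lambda_j)$ tend to $0$ in $L^1_{\rm loc}$, and by \eqref{eq:W2p} they are bounded in $W^{2,p}_{\rm loc}$. Passing to the limit in the equation we would get $0=1$. This proves \eqref{eq:lambda}.

By \eqref{eq:W2p} again, we may assume that $w_j/s_j\to u$ in $C^1_{\rm loc}(\reg\partial E)$. We claim that $u\not\equiv0$. Otherwise $|(F_j\Delta E_j)\setminus B_\rho(\sing\partial E)|=o(s_j)$ for each $\rho>0$, and hence also for some sequence $\rho=\rho_j\to0$. Proposition \ref{prop:nonconc}, applied with $2s_j$ in place of $s_j$, would then give $|F_j\Delta E_j|=o(s_j)$, against \eqref{eq:size}.

\medskip
\textbf{Step 4.} We reach a contradiction by proving that $u\equiv0$. For $f\in C^1(M)$ set
\[
T_j(f):=\frac{n-1}{s_j}\Big(\int_{\partial F_j}f-\int_{\partial E_j}f\Big)-\frac{n\lambda_j}{s_j}\int_M(\chi_{F_j}-\chi_{E_j})f-\frac{n(\lambda_j-H_j)}{s_j}\int_{E_j}(f-\bar f).
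\]
By Lemma \ref{lem:weight}, \eqref{eq:size} and \eqref{eq:lambda}, the functionals $T_j$ are uniformly bounded on $C^1(M)$. Since $|F_j|=|E_j|$, it follows from \eqref{eq:muCMC}, \eqref{eq:smallmoments} and \eqref{eq:lagrange} that $T_j(f_i)\to0$ for every $i$. By \eqref{eq:basis}, $T_j(f)\to0$ for every $f\in C^1(M)$.

Let $B$ be a small ball centered at a regular point of $\partial E$, in which the signed distance $d$ from $\partial E$ is smooth, and let $\varphi\in C_c^\infty(B)$. Take $f=\varphi d+\tilde f$, where $\tilde f$ is smooth, supported away from $\partial E$, and such that $\int_Ef=\int_Mf=0$ for the metric $g_t$. The third term of $T_j(f)$ tends to $0$ by \eqref{eq:lambda}. The second tends to $0$ because $f$ vanishes on $\partial E$ and $F_j\Delta E_j$ lies in shrinking neighborhoods of $\partial E$. By the area formula for graphs, the first converges to
\[
(n-1)\int_{\partial E}u\,(\partial_\nu f+Hf)=(n-1)\int_{\partial E}u\varphi .
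\]
Hence $\int_{\partial E}u\varphi=0$ for all such $\varphi$. So $u\equiv0$, which contradicts Step 3. \qed

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:bumpy}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Inequality \eqref{eq:QII} passes to limits, because the volume of a fixed competitor can be adjusted by a small diffeomorphism. Hence $\kappa(g_t,v)$ is upper semicontinuous in $t$, and jointly in $(t,v)$ for $v\ne1/2$. In particular it is measurable.

Let $N$ and $c$ be given by Theorem \ref{thm:upgrade}, and let $\eps\le c$. Then $\kappa(g_t,v)\ge\eps$ for all $t$ in the set $\mathcal G_{\eps/c}$ of Proposition \ref{prop:moments}. This proves \eqref{eq:main}. Density follows by replacing $(f_i)$ with $(af_i)$ for small $a>0$. The last assertion follows from Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bumpy}]
For $k\in\N$, let $\mathcal Z_k$ be the set of metrics $g$ for which some isoperimetric set $E\in\A(g,v)$ carries a function $u$ on $\reg\partial E$ such that $Lu$ is constant and
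\[
\int u=0,\qquad\|u\|_{L^1}=1,\qquad\|u\|_{W^{1,2}}+|Lu|\le k .
\]
The set $\mathcal Z_k$ is closed. Indeed, along a converging sequence of metrics, the boundaries and the functions subconverge smoothly away from the singular set of the limit. The $L^2$ bound prevents any loss of $L^1$ norm near that set. By Theorem \ref{thm:main}, it remains to show that $g\notin\mathcal Z_k$ if $\kappa:=\kappa(g,v)>0$.

Let $E$ be isoperimetric for such a metric, and let $X$ be the space of functions in $C_c^\infty(\reg\partial E)$ with mean zero. Applying \eqref{eq:QII} to a volume preserving deformation with initial normal speed $\varphi\in X$, we get
\begin{equation}\label{eq:strict}
q(\varphi):=\int_{\partial E}|\nabla\varphi|^2-\big(|\sff|^2+\mathrm{Ric}(\nu,\nu)\big)\varphi^2\ge2\kappa\Big(\int_{\partial E}|\varphi|\Big)^2 .
\end{equation}
In particular $\int|\sff|^2\varphi^2\le C\|\varphi\|_{W^{1,2}}^2$ on $X$. By \ref{A:reg} the singular set has zero capacity, so $X$ is dense in the space of $W^{1,2}$ functions with mean zero. Thus $q$ is continuous on that space, and \eqref{eq:strict} holds there. If $u$ belongs to it and $Lu$ is constant, then $u$ is $q$-orthogonal to $X$. So $q(u)=0$, and $u=0$.
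\end{proof}

\subsection{Proof of Lemma \ref{lem:quadratic}}

Suppose that \eqref{eq:linear} fails with $K=j$ for some $g_j$, $E_j$, $F_j$. Then $b_j:=\big||F_j|-|E_j|\big|\to0$, and we may assume that $g_j\to g_\infty$ and $F_j\to F\in\A(g_\infty,v)$. Choose a smooth vector field $Y$ with $\int_F\dv Y\ne0$. Flowing $F_j$ along $Y$ for a time $O(b_j)$, we obtain a set in $\A(g_j,v)$ with perimeter at most $P(F_j)+Cb_j$. For large $j$ this is less than $P(E_j)$, which is impossible. This proves \eqref{eq:linear}.

Suppose now that $\D_j(F_j)<-js_j^2$, where $s_j:=|F_j\Delta E_j|$. Then $s_j\to0$ and $P(F_j)\le P(E_j)+Cs_j$. We may assume that $g_j\to g_\infty$ and $E_j\to E$. In a small ball $B'$ centered at a regular point of $\partial E$, the signed distance functions from $\partial E_j$ are smooth with uniform bounds. Let $X_j$ be their gradients, which extend the outer normals. Take $\zeta\in C_c^\infty(B';[0,1])$ equal to $1$ on a smaller concentric ball $B$. By the divergence theorem, and by Lemma \ref{lem:weight} applied to $1-\zeta$,
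\begin{equation}\label{eq:tilt}
\begin{aligned}
\frac12\int_{\partial^*F_j}\zeta\,|\nu-X_j|^2&=\int_{\partial^*F_j}\zeta-\int_{\partial E_j}\zeta-\int_M(\chi_{F_j}-\chi_{E_j})\dv(\zeta X_j)\\
&\le P(F_j)-P(E_j)+Cs_j\le Cs_j .
\end{aligned}
\end{equation}

Let $Y$ be a smooth vector field supported in $B$ with $\int_E\dv Y\neq0$, and let $\Phi_\sigma$ be its flow. There are $\sigma_j=O(s_j)$ such that $|\Phi_{\sigma_j}(F_j)|=|E_j|$. We have
\[
\frac{d}{d\sigma}\Big|_{\sigma=0}\D_j(\Phi_\sigma(F_j))=\int_{\partial^*F_j}\Theta_j(x,\nu),\qquad\Theta_j(x,\nu):=\dv Y-\langle\nabla_\nu Y,\nu\rangle-H_j\langle Y,\nu\rangle .
\]
Let $Z_j$ be the sum of $\Theta_j(x,X_j)X_j$ and of the gradient of $\Theta_j(x,\cdot)$ along the unit sphere at $X_j$. This vector field is supported in $B$ and bounded in $C^1$. By Taylor's formula,
\[
|\Theta_j(x,\nu)-\langle Z_j,\nu\rangle|\le C\chi_B\,|\nu-X_j|^2\qquad\text{for }|\nu|=1 .
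\]
Since $E_j$ has mean curvature $H_j$, we have $\int_{E_j}\dv Z_j=\int_{\partial E_j}\Theta_j(x,\nu)=0$. Hence, by \eqref{eq:tilt},
\[
\Big|\int_{\partial^*F_j}\Theta_j(x,\nu)\Big|\le\Big|\int_M(\chi_{F_j}-\chi_{E_j})\dv Z_j\Big|+Cs_j\le Cs_j .
\]
The second derivative of $\sigma\mapsto\D_j(\Phi_\sigma(F_j))$ is uniformly bounded. As $E_j$ is isoperimetric, we conclude that $0\le\D_j(\Phi_{\sigma_j}(F_j))\le\D_j(F_j)+Cs_j^2$. This is a contradiction for large $j$. \qed

\subsection{Estimates for nested almost minimizers}

Let $\Omega$ be a Riemannian manifold, not necessarily complete, and let $\Lambda$ be fixed. For $\eta>0$, we say that $(E,G)$ is an \emph{$\eta$-pair} in $\Omega$ if $E\subset G$ are $\Lambda$-minimizers in $\Omega$, the mean curvature $H_E$ is constant, and $|H_G-H_E|\le\eta$. The aim of this subsection is the following special case of non-concentration.

\begin{prop}\label{prop:nested}
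Let $g_j\to g_\infty$ locally smoothly on $\Omega$, and let $0<s_j\to0$. Let $(E_j,G_j)$ be $s_j$-pairs in $(\Omega,g_j)$ with $|G_j\setminus E_j|\le s_j$ and $E_j\to E$. Then
\[
|(G_j\setminus E_j)\cap B_{\rho_j}(Z)|=o(s_j)
\]
for every compact set $Z\subset\sing\partial E$ and every sequence $\rho_j\to0$.
\end{prop}

We may assume $n\ge8$. Given an $\eta$-pair, a point $x\in\partial E$ and a radius $r$, let $\operatorname{med}(x,r)$ be the least $a\in[0,\infty]$ such that $\dist(\cdot,\partial G)\le a$ on at least half of $\partial E\cap B_r(x)$, with respect to $\haus^{n-1}$. We set
\[
\m(x,r):=\operatorname{med}(x,r)+\eta r .
\]
We begin with a covering lemma.

\begin{lemma}\label{lem:cover}
Let $g_j\to g_\infty$ locally smoothly on $\Omega$, and let $\eta_j\le s_j\to0$. Let $(E_j,G_j)$ be $\eta_j$-pairs such that $E_j$ and $G_j$ converge to $E$. Assume that the graph functions of \ref{A:graph} satisfy $w_j/s_j\to u$ locally uniformly on $\reg\partial E$, with $u\in L^1(\partial E)$. Let $Z\subset\sing\partial E$ be compact, and let $\theta\in(0,1)$.

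Then there are a neighborhood $U$ of $Z$, a radius $r<\theta$, and finitely many sequences $z_{ij}\in\partial E_j$ converging to points $z_i\in Z$, such that for large $j$
\[
U\subset\bigcup_iB_r(z_{ij}),\qquad\sum_ir^{n-1}\m_j(z_{ij},r)\le\theta s_j .
\]
\end{lemma}

\begin{proof}
For small $\rho>0$, let $\{z_i\}$ be a maximal $\rho$-separated subset of $Z$, and put $U:=B_\rho(Z)$. Choose $r\in(3\rho,4\rho)$ such that $\haus^{n-1}(\partial E\cap\partial B_r(z_i))=0$ for all $i$, and choose $z_{ij}\in\partial E_j$ converging to $z_i$. The balls $B_r(z_{ij})$ cover $U$ for large $j$. Set
\[
a_i:=4\fint_{\partial E\cap B_r(z_i)}(u+1).
\]
By Chebyshev's inequality, $u<a_i$ on a compact subset of $\reg\partial E\cap B_r(z_i)$ that carries two thirds of the measure of $\partial E\cap B_r(z_i)$. Hence, by \ref{A:compact} and \ref{A:graph}, $\m_j(z_{ij},r)\le3a_is_j$ for large $j$. The balls $B_r(z_i)$ have bounded overlap, so the density estimates give
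\[
\sum_ir^{n-1}\m_j(z_{ij},r)\le Cs_j\int_{\partial E\cap B_{4\rho}(Z)}(u+1),
\]
with $C$ independent of $\rho$. Since $\haus^{n-1}(Z)=0$, the integral tends to $0$ with $\rho$.
\end{proof}

Next comes the nonlinear Harnack inequality. Let $\beta$ be the constant in \ref{A:BG}, and put $R:=10/\beta^2$.

\begin{lemma}\label{lem:harnack}
Let $\mathcal K$ be a $C^\infty_{\rm loc}$-compact set of metrics on $\Omega$, and let $\Omega'\Subset\Omega$ be open. There are $C,r_0>0$ such that, for every metric in $\mathcal K$, every $\eta\in(0,1]$ and every $\eta$-pair $(E,G)$,
\[
|(G\setminus E)\cap B_r(x)|\le Cr^{n-1}\m(x,r)
\]
whenever $x\in\partial E$, $r\le r_0$ and $B_{Rr}(x)\subset\Omega'$.
\end{lemma}

\begin{proof}
If not, there are metrics $g_j\in\mathcal K$ and $\eta_j$-pairs $(E_j,G_j)$ such that, with $D_j:=G_j\setminus E_j$,
\[
S_j:=\sup\Big\{\frac{|D_j\cap B_r(x)|}{r^{n-1}\m_j(x,r)}:\ x\in\partial E_j,\ r\le\frac1j,\ B_{Rr}(x)\subset\Omega'\Big\}\to\infty .
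\]
Note that $S_j\le C/\eta_j$ is finite. Choose $(x_j,r_j)$ where the ratio is at least $S_j/2$, and rescale distances by $1/r_j$ in normal coordinates at $x_j$. We keep the same notation and the same numbers $\eta_j$. Then the ratio is unchanged, while now $|H_{G_j}-H_{E_j}|\le r_j\eta_j$. Put $s_j:=\m_j(0,1)\ge\eta_j$. We have
\begin{equation}\label{eq:lower}
|D_j\cap B_1|\ge S_js_j/2,
\end{equation}
so that $s_j\to0$. Since $R\ge4$, we also have
\begin{equation}\label{eq:upper}
|D_j\cap B_r(z)|\le S_j\,r^{n-1}\m_j(z,r)\qquad\text{for }z\in\partial E_j\cap B_2,\ r\le1/2 .
\end{equation}
By \ref{A:compact}, we may assume that $E_j\to E$ and $G_j\to G$, where $E\subset G$ minimize the Euclidean perimeter in $B_R$ and $0\in\partial E$.

\medskip
\textbf{Step 1.} We show that $E=G$ in $B_{4/\beta}$. The points of $\partial E_j\cap B_1$ within distance $s_j$ of $\partial G_j$ form a set whose measure is bounded below. The perimeter measures converge, so for large $j$ this set is not contained in a fixed small neighborhood of $\sing\partial E$. Hence there are points
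\begin{equation}\label{eq:yj}
\partial E_j\ni y_j\to y\in\reg\partial E\cap\overline{B_1}\qquad\text{with}\qquad\dist(y_j,\partial G_j)\le s_j .
\end{equation}
In particular $y\in\partial G$.

By \ref{A:touch}, the function equal to $0$ on $\reg\partial E\cap\partial G$ and to $1$ on the rest of $\reg\partial E$ is locally constant. Applying \ref{A:BG} to it in $B_{R-1}(y)$, we get $\partial E\subset\partial G$ in $B_{\beta(R-1)}(y)$. The opposite inclusion is proved in the same way. Since $E\subset G$, it follows that $E=G$ in this ball, which contains $B_{4/\beta}$.

\medskip
\textbf{Step 2.} We estimate $D_j$ away from the singular set. Let $w_j\ge0$ be the graph functions over $\reg\partial E\cap B_{4/\beta}$. They satisfy $|L_jw_j|\le r_js_j=o(s_j)$. By \eqref{eq:W2p} and \eqref{eq:linharnack}, we may assume that on each connected component $w_j/s_j$ converges locally uniformly to a limit $u$. This limit is either identically $+\infty$ there, or a nonnegative solution of $\Delta u+|\sff|^2u=0$. By \eqref{eq:yj}, $u(y)\le1$.

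The functions $\min\{u,k\}$ are bounded and superharmonic. Applying \ref{A:BG} and letting $k\to\infty$, we obtain $\int_{\partial E\cap B_4}u\le C$. In particular $u$ is finite on $\reg\partial E\cap B_4$. Therefore, for every neighborhood $U$ of $Z:=\sing\partial E\cap\overline{B_1}$, there is $C_U$ such that
\begin{equation}\label{eq:away}
|(D_j\cap B_1)\setminus U|\le C_Us_j\qquad\text{for large }j .
\end{equation}

\medskip
\textbf{Step 3.} We absorb the remaining part. Let $U$ be given by Lemma \ref{lem:cover}, applied in $B_4$ with $\theta=1/4$. By \eqref{eq:upper}, $|D_j\cap U|\le S_js_j/4$ for large $j$. Together with \eqref{eq:lower} and \eqref{eq:away}, this gives $S_j/2\le C_U+S_j/4$. This contradicts $S_j\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nested}]
It is enough to prove the conclusion along a subsequence of any given subsequence. Note that $G_j\to E$. By \eqref{eq:W2p} we may assume that $w_j/s_j\to u$ locally uniformly on $\reg\partial E$. Since $|G_j\setminus E_j|\le s_j$, we have $\int_{\partial E}u\le1$. Given $\theta\in(0,1)$, Lemmas \ref{lem:cover} and \ref{lem:harnack} provide a neighborhood $U$ of $Z$ with $|(G_j\setminus E_j)\cap U|\le C\theta s_j$ for large $j$. The constant $C$ does not depend on $\theta$, and the claim follows.
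\end{proof}

\subsection{Proof of Proposition \ref{prop:nonconc}}

Write $U_j:=B_{\rho_j}(\sing\partial E)$. It suffices to estimate $|(F_j\setminus E_j)\cap U_j|$, because $E_j\setminus F_j$ is treated by passing to complements. Let $K$ be as in Lemma \ref{lem:quadratic}. By \eqref{eq:submod} and \eqref{eq:quadratic},
\begin{equation}\label{eq:union}
\D_j(F\cup E_j)\le\D_j(F)+K|E_j\setminus F|^2\qquad\text{for every }F.
\end{equation}
Fix $A\ge1$. Let $G_j$ minimize, among the sets $G\supset E_j$, the functional
\[
\mathcal F_j(G):=\D_j(G)+2K|G\setminus E_j|^2-As_j\,|(G\setminus E_j)\cap U_j| ,
\]
and put $D_j:=G_j\setminus E_j$. From $\mathcal F_j(G_j)\le\mathcal F_j(E_j)=0$ and \eqref{eq:quadratic} we get $K|D_j|\le As_j$.

Let $F$ be any set, and let $b:=|F\Delta G_j|$. Note that $|E_j\setminus F|\le b$. Comparing $G_j$ with $F\cup E_j$ and using \eqref{eq:union}, we find
\[
\D_j(G_j)\le\D_j(F)+Kb^2+2K(2|D_j|b+b^2)+As_jb\le\D_j(F)+5As_jb+3Kb^2 .
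\]
Hence the sets $G_j$ are $\Lambda$-minimizers for a fixed $\Lambda$, and $|H_{G_j}-H_j|\le5As_j$ by \ref{A:first}. Proposition \ref{prop:nested}, with $5As_j$ in place of $s_j$, gives $|D_j\cap U_j|=o(s_j)$. By \eqref{eq:quadratic}, it follows that $\mathcal F_j(G_j)\ge-o(s_j^2)$. On the other hand, by \eqref{eq:union},
\[
\mathcal F_j(G_j)\le\mathcal F_j(F_j\cup E_j)\le(1+3K)s_j^2-As_j\,|(F_j\setminus E_j)\cap U_j| .
\]
Therefore $\limsup_js_j^{-1}|(F_j\setminus E_j)\cap U_j|\le(1+3K)/A$. We conclude by letting $A\to\infty$. \qed

\subsection{Proof of Theorem \ref{thm:universal}}

In this subsection $\D(F):=P(F;B_{7/4})-P(E;B_{7/4})$. This is nonnegative when $F\Delta E\subset B_{3/2}$, and it satisfies \eqref{eq:submod}. By \eqref{eq:submod} and by passing to complements, it is enough to consider $F\supset E$.

Suppose then that there are minimizers $E_j$ and sets $F_j\supset E_j$ with $F_j\setminus E_j\subset B_1$ and $\D_j(F_j)<\sigma_j^2/j$, where $\sigma_j:=|F_j\setminus E_j|$. Put $\eta_j:=2\sigma_j/j$. Let $G_j$ minimize
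\[
\D_j(G)+|(G\setminus E_j)\setminus B_1|^2-\eta_j\,|(G\setminus E_j)\cap B_1|
\]
among the sets with $E_j\subset G\subset E_j\cup B_{3/2}$. Let $a_j$ and $b_j$ be the volumes of the parts of $G_j\setminus E_j$ inside and outside $B_1$. Comparison with $F_j$ gives $b_j^2-\eta_ja_j\le-\eta_j\sigma_j/2$. Hence
\[
a_j\ge\sigma_j/2>0,\qquad\eta_j\le4a_j/j,\qquad b_j^2\le4a_j^2/j .
\]
If $F\Delta G_j\Subset B_{3/2}$, comparison with $F\cup E_j$ and \eqref{eq:submod} give
\[
\D_j(G_j)\le\D_j(F)+(\eta_j+2b_j)|F\Delta G_j|+|F\Delta G_j|^2 .
\]
So the sets $G_j$ are $\Lambda$-minimizers in $B_{3/2}$, and $\|H_{G_j}\|_\infty=o(a_j)$.

We may assume that $E_j\to E$ and $G_j\to G$ in $B_{3/2}$. The limits are nested, have zero mean curvature, and agree outside $\overline{B_1}$. No component of $\reg\partial E$ or $\reg\partial G$ in $B_{3/2}$ is contained in $\overline{B_1}$. Indeed, by \ref{A:reg} the singular set can be cut off in the first variation formula, so such a component would be a compactly supported stationary varifold. By \ref{A:touch} we conclude that $\partial E=\partial G$, and hence $E=G$, in $B_{3/2}$.

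Thus $s_j:=a_j+b_j\to0$. By \eqref{eq:W2p}, we may assume that $w_j/s_j$ converges locally uniformly on $\reg\partial E\cap B_{3/2}$ to a nonnegative solution of $\Delta u+|\sff|^2u=0$. Since $b_j=o(s_j)$, this solution vanishes outside $\overline{B_1}$, and by the strong maximum principle it vanishes identically. Together with Proposition \ref{prop:nested} for $Z=\sing\partial E\cap\overline{B_1}$, this gives $a_j=o(s_j)$. This is impossible, because $a_j/s_j\to1$. \qed

\appendix

\section{Regularity of almost minimizers}\label{app}

A set $E$ of locally finite perimeter is a \emph{$\Lambda$-minimizer} in a Riemannian manifold $\Omega$ if
\[
P(E;W)\le P(F;W)+\Lambda|E\Delta F|
\]
whenever $W$ is open and $E\Delta F\Subset W\Subset\Omega$. We denote by $\partial E$ the support of the perimeter measure and by $\nu$ the outer normal. For \ref{A:reg}--\ref{A:graph} we refer to \cite[Part III]{Maggi}, \cite{Morgan} and \cite[Chapter 9]{GT}.

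\begin{enumerate}[label=(A\arabic*),leftmargin=*,itemsep=4pt]
\item\label{A:reg} The perimeter measure is $\haus^{n-1}|_{\partial E}$. It satisfies upper and lower density estimates, locally uniformly in the point and in the metric. The regular part $\reg\partial E$ is a $C^{1,\gamma}$ hypersurface for each $\gamma<1$. The set $\sing\partial E$ is closed and has Hausdorff dimension at most $n-8$; it is empty if $n\le7$.

\item\label{A:first} The flow $\Phi_\sigma$ of a compactly supported vector field $Y$ satisfies $|\Phi_\sigma(E)\Delta E|\le|\sigma|\int_{\partial E}|\langle Y,\nu\rangle|+o(\sigma)$. Consequently there is a function $H_E$, with $|H_E|\le\Lambda$, such that $\int_{\partial E}\dv_{\partial E}Y=\int_{\partial E}H_E\langle Y,\nu\rangle$ for all such $Y$.

\item\label{A:compact} Let $g_j\to g_\infty$ locally smoothly, and let $E_j$ be $\Lambda_j$-minimizers with $\Lambda_j\to\Lambda$. Then a subsequence converges in $L^1_{\rm loc}$ to a $\Lambda$-minimizer $E$. The perimeter measures converge weakly. The boundaries converge locally in the Hausdorff sense, and as $C^{1,\gamma}$ graphs near $\reg\partial E$. The graphs converge smoothly if each $H_{E_j}$ is constant.

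\item\label{A:graph} In the setting of \ref{A:compact}, assume that each $H_{E_j}$ is constant, and let $F_j$ be a second sequence of $\Lambda$-minimizers converging to $E$. Near compact subsets of $\reg\partial E$, the boundary $\partial F_j$ is the normal graph over $\partial E_j$ of a function $w_j$. We regard $w_j$ as a function on $\reg\partial E$. It tends to $0$ in $C^{1,\gamma}_{\rm loc}$ and belongs to $W^{2,p}_{\rm loc}$ for all $p<\infty$.

Over $W\Subset\reg\partial E$, the distance from points of $\partial E_j$ to $\partial F_j$ is $(1+o(1))|w_j|$, and the volume of $F_j\Delta E_j$ is $(1+o(1))\int_W|w_j|$. Subtracting the two mean curvature equations gives
\[
L_jw_j=H_{E_j}-H_{F_j},
\]
where $L_j$ is a linear operator whose coefficients converge in $C^{0,\gamma}_{\rm loc}$ to those of the Jacobi operator of $\partial E$. Hence, for open sets $W\Subset W'\Subset\reg\partial E$, for $1<p<\infty$, and for large $j$,
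\begin{equation}\label{eq:W2p}
\|w_j\|_{W^{2,p}(W)}\le C\big(\|w_j\|_{L^1(W')}+\|H_{F_j}-H_{E_j}\|_\infty\big).
\end{equation}
If moreover $E_j\subset F_j$ and $W$ is connected, then $w_j\ge0$ and
\begin{equation}\label{eq:linharnack}
\sup_Ww_j\le C\big(\inf_Ww_j+\|H_{F_j}-H_{E_j}\|_\infty\big).
\end{equation}

\item\label{A:touch} Let $E\subset G$ be $\Lambda$-minimizers with zero mean curvature. If a connected component of the regular part of one boundary meets the other boundary, then it is contained in the regular part of the latter. Indeed, at a common point the tangent cones of the second boundary lie in a half-space, so the point is regular for both boundaries, and Hopf's maximum principle applies.

\item\label{A:BG} Let $n\ge8$. There are $\beta\in(0,1)$ and $C$, depending only on $n$, with the following property. Let $E$ minimize the perimeter in $B_r(x)\subset\R^n$, with $x\in\partial E$. Let $u\ge0$ be bounded, locally Lipschitz and weakly superharmonic on $\reg\partial E\cap B_r(x)$. Then
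\[
\int_{\partial E\cap B_{\beta r}(x)}u\le Cr^{n-1}\inf_{\reg\partial E\cap B_{\beta r}(x)}u .
\]
This is the weak Harnack inequality of Bombieri and Giusti \cite{BG}. It applies to functions defined only on the regular part because the singular set has zero capacity, see \cite{Simon}.
\end{enumerate}

We end with an elementary consequence of almost minimality.

\begin{lemma}\label{lem:weight}
Let $E$ be a $\Lambda$-minimizer in a closed manifold $M$. For every set $F$ of finite perimeter and every nonnegative $f\in C^1(M)$,
\[
\int_{\partial E}f\le\int_{\partial^*F}f+\big(\Lambda\|f\|_\infty+\|\nabla f\|_\infty\big)|E\Delta F| .
\]
If $F$ is also a $\Lambda$-minimizer, then $\big|\int_{\partial E}f-\int_{\partial F}f\big|\le C(\Lambda)\|f\|_{C^1}|E\Delta F|$ for every $f\in C^1(M)$.
\end{lemma}

\begin{proof}
We may assume that $f$ is smooth. For almost every $a\in(0,\|f\|_\infty)$, set $W:=\{f>a\}$ and compare $E$ with $(F\cap W)\cup(E\setminus W)$. This gives
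\[
P(E;W)\le P(F;W)+\haus^{n-1}\big((E\Delta F)\cap\{f=a\}\big)+\Lambda|E\Delta F| .
\]
Integrating in $a$ and using the coarea formula proves the first assertion. For the second, exchange the roles of $E$ and $F$, and write $f=(f+\|f\|_\infty)-\|f\|_\infty$.
\end{proof}

\end{document}
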